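\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\SL}{SL}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\q}{\mathfrak{q}}

\begin{document}

\title{Non-vanishing cotangent cohomology for log terminal threefold singularities}
\author{Claude}
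\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that an isolated log terminal threefold singularity with simply connected link is never rigid. This gives a converse to Schlessinger's rigidity theorem in dimension three: an isolated log terminal singularity is a quotient singularity if and only if its universal cover is rigid. Along the way we show that rigid isolated canonical Gorenstein threefold singularities are weighted homogeneous, and we classify those that carry an action of a two-dimensional torus.
\end{abstract}

\section*{Introduction}
Let $X$ be a normal complex analytic germ which is smooth away from its base point. It is \emph{rigid} if its first cotangent cohomology module $T^1_X$ vanishes. Schlessinger proved that $X$ is rigid if it is a quotient singularity of dimension at least three \cite{Sch71}. In dimension two, Chen, Hu, Wu and Yau recently proved that only the smooth germ is rigid \cite{CHWY26}. Thus three is the first dimension in which normal rigid singularities exist, and Schlessinger's examples there come from a non-trivial local fundamental group. Is such a group necessary?

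We show that it is when $X$ is log terminal: \emph{if $\dim X=3$, the link of $X$ is simply connected and $T^1_X=0$, then $X$ is smooth}. See Theorem \ref{main}. It follows that rigidity of the universal cover characterizes quotient singularities among isolated log terminal threefold singularities. Both statements fail in high dimension. We leave open whether the log terminal hypothesis can be dropped from the first.

Such a germ is canonical and Gorenstein. Deformations of these singularities were studied by Namikawa \cite{Nam97}, Gross \cite{Gro97}, and Friedman and Laza \cite{FL22}, with a view to smoothing Calabi--Yau threefolds. Their work describes $T^1_X$ in Hodge theoretic terms, and it shows that $T^1_X\ne0$ when $X$ is not $\QQ$-factorial. Non-rigidity is also classical for complete intersections, and the toric case is covered by Altmann \cite{Alt97}. The difficulty lies with factorial singularities of arbitrary embedding dimension.

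In Section \ref{sym} we treat all rigid canonical Gorenstein threefold germs. We show that they are weighted homogeneous, and we list those whose grading is not unique, see Theorem \ref{structure}. The quotient singularities among them were classified in \cite{CXYYZ17}. We find that there are infinitely many others.

In Section \ref{simply} we assume that the link is simply connected. Then $X$ is the cone over a log del Pezzo surface $S$, and rigidity forces $H^1(S,\Omega_S^{[1]}(k))=0$ for $k\ne0$. Passing between cotangent cohomology of a cone and twisted cohomology on its base is a technique of Schlessinger and Svanes \cite{Sva75}. We use it in the form given by Christophersen and Ilten \cite[Section 2]{CI14}, through local duality and the Atiyah extension. The vanishing expresses the Hilbert function of the one-forms on $S$ in terms of that of $X$. This bounds the degrees of the first two generators of the cone, and the bound is strong enough to make $X$ a complete intersection.

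The last section contains the application to quotient singularities and an example concerning Calabi--Yau threefolds.

\section{Preliminaries}
\subsection{Cotangent cohomology}
By a \emph{threefold germ} we mean a normal three-dimensional complex analytic germ $(X,0)$ which is smooth away from $0$. We take a contractible Stein representative and write $U=X\setminus 0$, $L$ for the link and $R=\widehat\CO_{X,0}$. Log terminal germs are rational, and for Gorenstein germs the conditions log terminal, canonical and rational agree. By Artin approximation $X$ is algebraizable and is determined by $R$.

Assume $X$ is Gorenstein. We have $T^1_X=\Ext^1(\Omega_X,\CO_X)$, so local duality gives
\begin{equation}\label{dual}
(T^1_X)^\ast\simeq H^2_\m(\Omega_X)\simeq H^1(U,\Omega^1_U)\, .
\end{equation}
We also have $T^1_X\simeq H^1(U,\Theta_U)$, since $X$ has depth three \cite{Sch71}.

Suppose that $\mu_n$ acts on $\CC^4$ with weights $w_1,\dots,w_4$, that $f$ has weight $c$, and that $Y=\{f=0\}$ is a threefold germ on which the action is free outside $0$. Then $Y/\mu_n$ is Gorenstein if and only if $\sum w_i\equiv c \pmod n$, and it is log terminal if and only if $Y$ is. The second description of $T^1$ shows that
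\begin{equation}\label{quot}
T^1_{Y/\mu_n}=(T^1_Y)^{\mu_n}=\text{the weight $c$ part of }\ \CO_{\CC^4,0}/(f,\partial_1f,\dots,\partial_4f)\, .
\end{equation}

\subsection{Logarithmic forms}
Let $\pi:\widetilde X\to X$ be a resolution of a threefold germ which is an isomorphism over $U$ and such that $E=\pi^{-1}(0)_{\mathrm{red}}$ is a simple normal crossing divisor. Set $\mathcal K^p=\Omega^p_{\widetilde X}(\log E)(-E)$. We use the following results from \cite{Ste83} and \cite{Ste85}.

\begin{theorem}[Steenbrink]\label{steen}
With this notation:
\begin{enumerate}
\item $R^q\pi_\ast\mathcal K^p=0$ for $p+q>3$.
\item The complex $\mathcal K^\bullet$ resolves the extension by zero of $\CC_U$. Hence the spectral sequence $E_1^{p,q}=(R^q\pi_\ast\mathcal K^p)_0$ converges to zero.
\item $H^q(E,\Omega^p_{\widetilde X}(\log E)|_E)\simeq \operatorname{Gr}_F^pH^{p+q}(L,\CC)$.
\item If $X$ is rational then $R^q\pi_\ast\mathcal K^0=0$ for $q>0$.
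\end{enumerate}
\end{theorem}

\subsection{Gradings}
A \emph{$\CC^\ast$-action} on $R$ is given by a minimal presentation $R=\CC[[u_1,\dots,u_m]]/I$ together with integer degrees for the $u_i$, such that $I$ is generated by homogeneous series. It is \emph{good} if the degrees are all positive or all negative. The germ $X$ is weighted homogeneous if and only if $R$ has a good action.

For any action, the homogeneous elements span a graded subring $A=\bigoplus_{k\in\ZZ}A_k$ of $R$. The ring $A_0$ is complete local, and $A$ and $A_{\ge0}$ are finitely generated over it. The ideal $\m=(u_1,\dots,u_m)$ is the unique maximal homogeneous ideal of $A$, and $R$ is the $\m$-adic completion of $A$.

\section{Symmetries of rigid singularities}\label{sym}
We first produce a $\CC^\ast$-action, and then determine what happens when this action is not good.

\subsection{Finding a $\CC^\ast$-action}
The first assertion below is known, see \cite{Nam97} and \cite{FL22}. We include the proof because the same vanishing gives the second. The passage from a vector field to a grading is that of Saito \cite{Sai71}.

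\begin{proposition}\label{action}
If $X$ is a rigid canonical Gorenstein threefold germ, then $\Cl(R)$ is a torsion group and $R$ has a non-trivial $\CC^\ast$-action.
\end{proposition}

\begin{proof}
We may assume that $X$ is singular. The group $H^1_E(\widetilde X,\Omega^1(\log E))$ is dual to $R^2\pi_\ast\mathcal K^2$, which is zero. Therefore $R^1\pi_\ast\Omega^1(\log E)$ injects into $H^1(U,\Omega^1_U)$, and \eqref{dual} gives
\begin{equation}\label{logvan}
R^1\pi_\ast\Omega^1(\log E)=0\, .
\end{equation}

By the residue sequence, $R^1\pi_\ast\Omega^1_{\widetilde X}$ is then spanned by the Chern classes of the components of $E$. So on curves in $E$, every line bundle on $\widetilde X$ has the same degrees as some complex linear combination of these components, and the coefficients may be taken rational. Over a rational singularity, a line bundle of degree zero on all these curves is torsion near $E$ \cite[12.1.4]{KM92}. Thus $\Cl(\CO_{X,0})$ is torsion. Line bundles on the punctured spectrum of $R$ descend to the henselian ring $\CO_{X,0}$ \cite[Th\'eor\`eme 3]{Elk73}, so $\Cl(R)$ is torsion as well.

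Units on $U$ have logarithms and $H^1(U,\CO_U)=0$, so the exponential sequence gives $H^1(L,\ZZ)=0$. Hence $H^0(E,\Omega^1(\log E)|_E)=0$, and \eqref{logvan} implies $R^1\pi_\ast\mathcal K^1=0$. In the spectral sequence of Theorem \ref{steen} we now have $E_1^{1,1}=E_1^{0,2}=0$, so $E_2^{3,0}=E_\infty^{3,0}=0$. Since $E_1^{3,0}=\omega_{X,0}$, a generator $\sigma$ of $\omega_X$ equals $d\eta$ for a two-form $\eta$ on $U$. Write $\eta=\iota_\xi\sigma$ with $\xi$ a vector field on $X$. The Lie derivative satisfies $\mathcal L_\xi\sigma=\sigma$.

As $0$ is an isolated singular point, $\xi$ preserves $\m$. Lift it to a derivation of $P$, where $R=P/I$ is a minimal presentation of codimension $e$. Suppose $\xi$ is nilpotent on $\m/\m^2$. Then it is nilpotent on $P$ modulo any power of the maximal ideal, hence on the Koszul homology of $R$, and hence on
$$\omega_R/\m\,\omega_R\simeq\Tor_e^P(R,\CC)^\ast\otimes\det(\m/\m^2)\, .$$
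This contradicts $\mathcal L_\xi\sigma=\sigma$. So the semisimple part of $\xi$ is non-zero. It preserves $I$, and in suitable coordinates it is $\sum\lambda_iu_i\,\partial/\partial u_i$. Any non-zero homomorphism $\sum\ZZ\lambda_i\to\ZZ$ assigns degrees to the $u_i$ for which $I$ is homogeneous.
\end{proof}

\subsection{Actions which are not good}
Rigidity plays no role in the next statement. Step 3 of its proof is a graded form of MacLane's construction of key polynomials \cite{Mac36}.

\begin{proposition}\label{notgood}
Let $X$ be a threefold germ with $\Cl(R)$ torsion. Assume $R$ has a non-trivial $\CC^\ast$-action which is not good. Then $R=\widetilde R^{\mu_n}$ for some $n\ge1$, where either $\widetilde R$ is regular or
$$\widetilde R=\CC[[u,v,x,y]]/(uv-g(x,y)),\qquad g\in(x,y)^2\, .$$
The group acts diagonally, the equation is semi-invariant, and the action is free on the punctured spectrum.
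\end{proposition}

\begin{proof}
\emph{Step 1: a cyclic cover.} Let $A\subset R$ be the graded subring. We claim that, after reversing the grading if necessary, there is a homogeneous prime divisor $F\subset\Spec A$ of one of two kinds:
\begin{itemize}
\item[(I)] $A_{<0}\ne0$ and $F\subset V(A_{<0})$;
\item[(II)] $A_{<0}=0$, $A_0=\CC[[t]]$ and $F\subset V(t)$.
\end{itemize}
If only one sign occurs among the degrees, then the normal ring $A_0$ has dimension two or one, and we are in case (I) or (II) respectively.

Suppose that both signs occur and that $\dim V(A_{<0})\le1$. Let $\m_0$ be the maximal ideal of $A_0$. If $\deg b<0\le\deg bc$, then a power of $bc$ lies in $\m_0A_{\ge0}$. Hence $\dim A_{\ge0}/\m_0A_{\ge0}\le1$, and this ring has finite length modulo some homogeneous $w\ne0$ of positive degree. By Nakayama's lemma $A_k\subset wA$ for $k\gg0$. So $V(A_{>0})=V(w)$ is a divisor, which proves the claim.

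Let $n$ be the order of $F$ in $\Cl(R)$ and write $nF=\operatorname{div}(\varphi)$ with $\varphi$ homogeneous. Form the cyclic cover
$$B=\bigoplus_{i=0}^{n-1}A(iF)\,s^i,\qquad s^n=\varphi\, .$$
Its completion $\widetilde R$ is a normal local domain which is \'etale over the punctured spectrum of $R$. In particular it has at most an isolated singularity.

The ring $B$ is graded by the group $\Lambda=(\ZZ\oplus\ZZ\tau)/(n\tau-\deg\varphi)$, with $s$ in degree $\tau$. From now on \emph{homogeneous} refers to $\Lambda$, so homogeneous elements are $\mu_n$-eigenvectors. We write $\deg$ for the image of the $\Lambda$-degree in $\QQ$. Set $\overline B=B/sB$. A homogeneous element is divisible by $s$ exactly when it has positive order along $F$. Hence a product of non-zero homogeneous elements of $\overline B$ is non-zero.

In case (I) every homogeneous element of negative degree is divisible by $s$. This forces $\deg s<0$, since otherwise such an element would be divisible by every power of $s$. In case (II) we have $\deg s=0$, and the elements of degree zero form the ring $\CC[[s]]$.

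\emph{Step 2: coordinates on $B[1/s]$.} In case (I) let $\q$ be the ideal generated by the homogeneous non-units of degree $\ge0$. No power $s^k$ lies in $\q$. Indeed, in a homogeneous expression for $s^k$ in these generators all coefficients would have degree $\le k\deg s$, and so would be divisible by $s^k$. Thus $B/\q=\CC[s]$. In case (II) let $\q=B_{>0}$, so that $B/\q=\CC[[s]]$.

In both cases $B_\q$ is regular of dimension two, and every graded module over $(B/\q)[1/s]$ is free. Therefore the $\q$-adic associated graded ring of $B[1/s]$ is a polynomial ring over $(B/\q)[1/s]$ in the classes of two homogeneous elements $x,y\in\q$. Dividing by powers of $s$ we may assume $x,y\notin sB$. Then $\deg x,\deg y\ge0$, and both are positive in case (II).

Let $P$ be the span of the homogeneous elements of $\CC[[s,x,y]]$. Comparing $\q$-adic expansions shows that $P\to B$ is injective. Now expand a homogeneous $b\in B$ in powers of $x$ and $y$. In case (II) the expansion is finite, with coefficients in $\CC((s))$. In case (I) each monomial $s^kx^iy^j$ that occurs has $k\ge \deg b/\deg s$. It follows that
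$$A_0\subset P\qquad\text{and}\qquad P[1/s]=B[1/s]\, .$$
In particular $B$ is a finitely generated $P$-algebra.

\emph{Step 3: the ring $\overline B$.} If $P\subset C\subset B$ is a subring and $C/sC\to\overline B$ is injective, then $C=B$. If $B=P$ we are done, so assume $B\ne P$. Call a graded subring $P\subset C\subset B$ \emph{admissible} if $C/sC$ is a polynomial ring $D[z]$, where $z$ is homogeneous of positive degree and $D$ is a one-dimensional graded ring which injects into $\overline B$ and satisfies one of the following conditions.
\begin{itemize}
\item[(a)] $D$ is finitely generated over $\CC$ by elements of positive degree. Its homogeneous ring of fractions $Q$ has $\Lambda$-graded pieces of dimension $\le1$, and $D$ contains all homogeneous elements of $Q$ of degree $\ge\deg z$.
\item[(b)] We are in case (I), and $D$ is a complete local ring concentrated in degree zero.
\end{itemize}

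Admissible rings exist. If one of $x,y$ has positive degree, say $y$, take $C=P$ and $z=y$, with $D=\CC[x]$ or $\CC[[x]]$. Otherwise let $D$ be the image of $P/sP=\CC[[x,y]]$ in $\overline B$. It is a proper quotient in which $x$ is not a zero divisor, so it is defined by one homogeneous equation $h$. Take $C=P[h/s]\simeq P[z]/(sz-h)$.

Let $C\ne B$ be admissible. We describe the kernel of $D[z]\to\overline B$. If $z$ maps to zero then the kernel is generated by $h=z$. This always happens in case (b), where the homogeneous elements of $D[z]$ are monomials in $z$.

Otherwise let $e\ge1$ be minimal such that $z^e$ has the $\Lambda$-degree of some non-zero $b\in Q$. As the kernel is non-zero, the image of $z^e/b$ in the homogeneous ring of fractions of $\overline B$ is algebraic over $\CC$. It lies in the part of $\Lambda$-degree zero, which is a field, so after rescaling $b$ it equals $1$. By (a) we have $b\in D$. Every non-zero homogeneous element of $Q'=Q[z]/(z^e-b)$ is a unit, so the kernel is generated by the monic polynomial $h=z^e-b$.

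In either case set $D'=D[z]/(h)$, lift $h$ to a homogeneous element of $C$, and put $z'=h/s\in B$. Since $s,h$ is a regular sequence in $C$, the ring $C'=C[z']$ is obtained from $C$ by adjoining a variable subject only to $sz'=h$. Thus
$$C'/sC'=D'[z'],\qquad \deg z'\ge\deg h\, .$$
If $h=z^e-b$ then $Q'/D'=\bigoplus_{i<e}(Q/D)z^i$, which vanishes in degrees $\ge\deg h$. So $C'$ is admissible. Moreover $C\cap sB=(s,h)C\subset sC'$. Each step therefore lowers the power of $s$ needed to bring a given element of $B$ into the subring. As $B$ is finitely generated over $P$, we reach $B$ in finitely many steps. Hence $B$ itself is admissible, and we write $\overline B=D[z]$.

\emph{Step 4: the equation.} The localization of $\widetilde R$ at the height two prime $(s,\m_D)$ is regular, so $D$ has embedding dimension at most two. If $\widetilde R$ is singular we can therefore choose new homogeneous elements $x,y$ such that
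$$\widehat D=\CC[[x,y]]/(g_0),\qquad \widetilde R=\CC[[s,z,x,y]]/(f),\qquad f\equiv g_0\bmod s\, ,$$
with $f$ homogeneous of order at least two.

Both the $z$-axis and the $s$-axis $V(\q)$ lie on $f=0$, which is smooth at their generic points. So $f$ contains monomials $sz^j$ and $s^iw$ with $i,j\ge1$ and $w\in\{x,y,z\}$. In case (a), $g_0$ contains pure powers of $x$ and of $y$, because these are not zero divisors in $D$. Thus $\deg f>\deg x,\deg y$. In case (b) we have $\deg f=\deg x=\deg y=0>\deg s$. In both cases comparing degrees gives $w=z$. Then
$$(j-1)\deg z=(i-1)\deg s\le0\, ,$$
so $j=1$. Now $f$ contains $sz$ but neither $s^2$ nor $z^2$, and the equivariant splitting lemma puts it in the required form.
\end{proof}

\subsection{Rigid quotients of hypersurfaces}
Let $p,q\ge2$, and let $\alpha$ be an integer such that $\alpha$ and $p-\alpha$ are prime to $p+q$. Define
$$X(p,q,\alpha)=\{uv=x^p+y^q\}/\mu_{p+q}\, ,$$
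where $u,v,x,y$ have weights $\alpha,p-\alpha,1,-1$. This is a canonical Gorenstein threefold germ. Links of isolated hypersurface singularities of dimension three are simply connected \cite{Mil68}, so the singular germ $uv=x^p+y^q$ is its universal cover. Hence it is not a quotient singularity. The germ $X(2,2,1)$ is the non-toric hyperconifold of Davies \cite{Dav13}.

\begin{theorem}\label{structure}
Every rigid canonical Gorenstein threefold germ is weighted homogeneous. Those having a non-trivial $\CC^\ast$-action which is not good, or equivalently an effective action of $(\CC^\ast)^2$, are precisely the Gorenstein cyclic quotients of $\CC^3$ which are smooth outside $0$ and the germs $X(p,q,\alpha)$.
\end{theorem}

\begin{proof}
The Tjurina algebra of $uv=x^p+y^q$ has basis $x^iy^j$ with $i\le p-2$ and $j\le q-2$. For these exponents $2\le p-(i-j)\le p+q-2$, so no basis element has weight $p$. By \eqref{quot}, $X(p,q,\alpha)$ is rigid. Cyclic quotients are rigid by \cite{Sch71}. All of these germs are weighted homogeneous and have an action of $(\CC^\ast)^2$, and any effective action of $(\CC^\ast)^2$ contains a non-trivial $\CC^\ast$-action which is not good.

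By Propositions \ref{action} and \ref{notgood}, it remains to identify a rigid Gorenstein germ of the form $\{uv=g(x,y)\}/\mu_n$. Let $c$ be the common weight of $uv$ and $g$. The Gorenstein condition says that $x$ and $y$ have opposite weights. The action is free on the punctured curve $u=v=g=0$, so we may take these weights to be $1$ and $-1$. Freeness on the $u$- and $v$-axes shows that the weights of $u$ and $v$ are prime to $n$. By \eqref{quot}, applied to the class of $1$, we have $c\not\equiv0$. Choose $p,q\ge1$ with $p\equiv c$ and $p+q=n$. Every monomial in $x,y$ of weight $c$ is divisible by $x^p$ or $y^q$, so
$$g=\beta x^p+\gamma y^q$$
with $\beta,\gamma$ invariant.

Rigidity gives a relation $x^p=c_0g+c_1g_x+c_2g_y$, where $c_0,c_1,c_2$ have weights $0,1,-1$. Set $y=0$. Then $x$ divides $c_1$ and $x^{n-1}$ divides $c_2$. Also $x^{p+1}$ divides $g_y$, because $g_y$ has weight $p+1$ and no constant term. If $\beta(0)=0$ the right hand side is therefore divisible by $x^{p+n}$, which is absurd. So $\beta$ is a unit, and by symmetry so is $\gamma$. It follows that $p,q\ge2$. Absorbing roots of $\beta$ and $\gamma$ into $x$ and $y$ gives $X(p,q,\alpha)$.
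\end{proof}

There are also infinitely many rigid germs outside this list.

\begin{example}
Let $k>1$ be prime to $30$ and set $n=k+30$. Let $\mu_n$ act on the compound Du Val singularity $x^2+y^3+z^5+w^k=0$ with weights $15,10,6,-1$. The equation has weight $30$, and the quotient is a canonical Gorenstein threefold germ. The Tjurina algebra has basis $y^iz^jw^l$ with $i\le1$, $j\le3$ and $l\le k-2$, and
$$2\le30-(10i+6j-l)\le n-2\, .$$
So the quotient is rigid. It is not in the list, since the equation of its universal cover has quadratic part of rank one.
\end{example}

\section{Cotangent cohomology for simply connected links}\label{simply}
Theorem \ref{structure} reduces our main result to a statement about graded rings, which we prove in the subsections below.

\begin{theorem}\label{main}
Let $X$ be a log terminal threefold germ with simply connected link. If $X$ is singular then $T^1_X\ne0$.
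\end{theorem}

\begin{proof}
A non-trivial torsion divisor class would give a connected \'etale cover of $U$ of degree $>1$. So $K_X$ is Cartier, and $X$ is canonical and Gorenstein. Suppose $T^1_X=0$. By Theorem \ref{structure}, $X$ is the germ at the vertex of $\Spec A$ for a positively graded $\CC$-algebra $A$. By Proposition \ref{action} the class group is torsion, hence trivial, so $A$ is factorial. Proposition \ref{ci} below shows that $X$ is a complete intersection. A rigid complete intersection is smooth.
\end{proof}

\begin{remark}
The dimension matters. The Pl\"ucker cone over the Grassmannian $\mathbb G(2,5)$ is a factorial log terminal isolated singularity of dimension seven with simply connected link, and it is rigid, see \cite{Sva75} or \cite[Theorem 3.1]{CI14}.
\end{remark}

For the rest of this section, $A$ is a positively graded factorial ring defining a singular rigid canonical Gorenstein threefold germ with simply connected link. We normalize the grading so that the degrees which occur have no common factor. We have $\omega_A\simeq A(-a)$, and $a>0$ because the singularity is rational \cite{Wat83}. We now write $U=\Spec A\setminus\{\m\}$ and $S=\Proj A$.

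\subsection{About the surface $S$}

\begin{lemma}\label{nodiv}
No non-trivial subgroup of $\CC^\ast$ fixes a divisor of $\Spec A$ pointwise.
\end{lemma}

\begin{proof}
Suppose $\mu_m$, with $m$ prime, fixes the divisor of a homogeneous prime element $x$. Then $x$ divides every homogeneous element of degree prime to $m$. Such elements exist and are not divisible by all powers of $x$, so $\deg x$ is prime to $m$. Setting $A'=A^{\mu_m}$ and $f=x^m\in A'$, we obtain $A=A'[x]/(x^m-f)$, where $x$ is now regarded as a variable over $A'$.

The first order deformation $x^m-f=\epsilon$ is trivial, so there is a derivation $\delta:A'[x]\to A$ with $\delta(x^m-f)=1$. Thus $\delta(f)$ has non-zero constant term. Restrict $\delta$ to $A'$, project to invariants and take the component of degree $-\deg f$. After scaling we get a derivation $\delta'$ of $A'$ with $\delta'(f)=1$. It has negative degree and is therefore locally nilpotent. By the slice theorem $A'$ is a polynomial ring $A''[f]$, and so $A=A''[x]$. This is impossible for an isolated singular point.
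\end{proof}

Consequently $S$ has finitely many singular points. Each is a quotient $\CC^2/\mu_r$ by an action which is free outside $0$, where $\mu_r$ is the stabilizer of the corresponding orbit. We call $r$ the \emph{order} of the point. As $A$ is factorial, $\Cl(S)$ is freely generated by the class $H$ of $\CO_S(1)$, and $K_S=-aH$. So $S$ is a log del Pezzo surface of Picard number one. It is rational and has topological Euler number $3$.

Removing finitely many orbits from $U$ leaves a simply connected $\CC^\ast$-bundle over the smooth locus of $S$, so that locus is simply connected. We may therefore apply the following theorem from \cite{HK14}.

\begin{theorem}[Hwang--Keum]
A log del Pezzo surface of Picard number one with simply connected smooth locus has at most three singular points.
\end{theorem}

Let $r_1\le r_2\le r_3$ be the orders of the singular points, where we fill up the list with $1$'s if there are fewer than three. Set $N=r_1r_2r_3$. The next lemma is well known, compare \cite{Kol08}.

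\begin{lemma}\label{lattice}
The $r_i$ are pairwise coprime, $H^2=1/N$ and $K_S^2=a^2/N$.
\end{lemma}

\begin{proof}
The Picard lattice of the minimal resolution is unimodular. The sublattice $M$ spanned by the exceptional curves has quotient $\Cl(S)\simeq\ZZ$, so it is primitive. Its discriminant group $\bigoplus\ZZ/r_i$ is thus isomorphic to that of the rank one lattice $M^\perp$, which is cyclic. Hence the $r_i$ are pairwise coprime and a generator of $M^\perp$ has square $N$. Finally, $\Cl(S)$ is the dual lattice of $M^\perp$.
\end{proof}

\begin{lemma}\label{except}
Neither of the following occurs:
\begin{enumerate}
\item $(r_1,r_2,r_3)=(1,2,3)$ and $a=2$;
\item $r_1=r_2=a=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a point of type $\frac1r(1,q)$, write $r/q=[b_1,\dots,b_l]$ as a Hirzebruch--Jung continued fraction, and let $qq'=1+r\rho$ with $0<q,q'<r$. Noether's formula on the minimal resolution reads
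$$K_S^2=9+\sum_{\text{singular points}}\Bigl(\sum_i(b_i-3)-2+\frac{q+q'+2}{r}\Bigr)\, .$$
In the first case this gives $K_S^2=6$ or $22/3$, whereas $a^2/N=2/3$.

In the second case $K_S^2=1/r$ with $r=r_3$, so $r>1$ and there is one singular point. The formula shows that $r$ divides $q+q'+1$. Hence $q+q'+1=r$ and $\sum(b_i-3)=-8$. Put $W(b)=\left(\begin{smallmatrix}b&-1\\1&0\end{smallmatrix}\right)$. Then
$$W(b_1)\cdots W(b_l)W(1)=\begin{pmatrix}r&-q'\\q&-\rho\end{pmatrix}W(1)=\begin{pmatrix}r-q'&-r\\q-\rho&-q\end{pmatrix}.$$
This matrix has trace $1$ and positive lower left entry. There is only one class of positive definite binary quadratic forms of discriminant $-3$, so it is conjugate to $W(1)$ in $\SL_2(\ZZ)$. The abelianization $\SL_2(\ZZ)\to\ZZ/12$ sends $W(b)$ to $b-3$. We get $\sum(b_i-3)\equiv0\pmod{12}$, a contradiction.
\end{proof}

\subsection{About $H^0(S,\Omega_S^{[1]}(k))$}
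Let $\Omega_S^{[1]}(k)$ be the reflexive hull of $\Omega^1_S\otimes\CO_S(k)$. Write $[\mathcal P]$ for $1$ or $0$ according as the statement $\mathcal P$ is true or false. Set
$$h_k=\dim A_k,\qquad g_k=h^0(S,\Omega_S^{[1]}(k)),\qquad e_k=[k>0]\cdot\#\{i: r_i\mid k\}\, .$$

\begin{proposition}\label{forms}
For every $k\in\ZZ$ we have $g_k=h_k+h_{k-a}-e_k-[k=0]$.
\end{proposition}

\begin{proof}
For $k<0$ we have $g_k=0$ by Bogomolov--Sommese vanishing, which says that $\Omega_S^{[1]}$ has no big subsheaf of rank one. Also $g_0=0$, since reflexive forms extend to the minimal resolution, which is rational. Both facts may be found in \cite{GKKP11}.

Let $k>0$. Contraction with the Euler vector field gives the Atiyah sequence
$$0\to\mathcal F\to\Omega^1_U\to\CO_U\to0\, ,$$
where $H^i(U,\mathcal F)_k=H^i(S,\Omega_S^{[1]}(k))$. For $f\in A_k$ the form $df$ maps to $kf$, so the sequence is exact on global sections in degree $k$. Now \eqref{dual} and rigidity give $H^1(S,\Omega_S^{[1]}(k))=0$. By Serre duality $h^2(S,\Omega_S^{[1]}(k))=g_{-k}=0$. Thus $\chi(\Omega_S^{[1]}(k))=g_k$. Since $A$ is Gorenstein with $a>0$, we also have $\chi(\CO_S(k))=h_k$ and $\chi(\CO_S(k-a))=h_{k-a}$.

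Apply Kawasaki's Riemann--Roch theorem \cite{Kaw79} to the class $\sum_p(-1)^p\,\Omega^p\otimes\CO(k)$ on the orbifold $S$. The main term is the orbifold Euler number $3-\sum(1-1/r_i)$. At a point of order $r$, an element $\zeta\ne1$ of $\mu_r$ contributes $\zeta^k/r$, because its trace on $\sum_p(-1)^p\,\Omega^p$ cancels the denominator in the formula. These contributions add up to $[r\mid k]-1/r$. Hence $h_k-g_k+h_{k-a}=e_k$.
\end{proof}

Let $x\in A$ be a non-zero homogeneous element of least positive degree $d$. Let $y$ be a homogeneous element outside $\CC[x]$ of least degree $d'$, so that $d\le d'$. Then $x$ is prime and does not divide $y$, so $x,y$ is a regular sequence.

\begin{lemma}\label{degrees}
We have $dd'\le2r_1r_2$ and $d-a<r_3$.
\end{lemma}

\begin{proof}
Multiplication by $x$ gives $g_k\ge g_{k-d}$. For $k<d'$ we have $h_k-h_{k-d}=[k=0]$. So Proposition \ref{forms} yields
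\begin{equation}\label{ineq}
e_k\le e_{k-d}+[k=a]+[k=d]\qquad\text{for }0<k<d'\, .
\end{equation}
Suppose $dd'>2r_1r_2$. Then $d'>\min(2r_1,r_2)\ge r_1$, and \eqref{ineq} with $k=r_1$ shows that $r_1\in\{a,d\}$. There are three cases.

\emph{Case $d=r_1$.} Here $d'>2r_2$. Let $e'_k$ be defined like $e_k$, but counting only $i=2,3$. Then \eqref{ineq} becomes $e'_k\le e'_{k-r_1}+[k=a]$. Taking $k=r_2$ gives $a=r_2$. Taking $k=2r_2$ shows that $2r_2-r_1$ equals $r_2$ or $r_3$. If it equals $r_2$ then $r_1=r_2=a=1$. Otherwise $r_3=2r_2-r_1>r_2$, and taking $k=r_3$ gives $r_3-r_1=r_2$. Then $r_2=2r_1$, so $(r_1,r_2,r_3)=(1,2,3)$ and $a=2$. Lemma \ref{except} excludes both possibilities.

\emph{Case $d<r_1=a$.} Again $d'>2r_2$. Since $e_d=0$, we may omit $[k=d]$ from \eqref{ineq}. By induction, for $k<d'$ we have $e_k\le1$, and $e_k=0$ unless $k\equiv r_1\pmod d$. Taking $k=2r_1$ and $k=r_2$ shows that $d$ divides $r_1$ and $r_2$, so $d=1$. But then $r_1r_2<d'$, while $e_{r_1r_2}\ge2$.

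\emph{Case $d>r_1=a$.} Taking $k=r_1$ gives $e_{r_1}\le1$, so $r_2>r_1$. For $r_1<k\le2r_1$ with $k<d'$, the inequality \eqref{ineq} reads $e_k\le[k=d]$. Thus $d=\min(2r_1,r_2)$, and therefore $d'>\max(2r_1,r_2)$. Taking $k=2r_1$ now gives $d=2r_1$. By induction, \eqref{ineq} implies $e_k\le[r_1\mid k]$ for $k<d'$. This fails for $k=r_2$.

We have proved $dd'\le2r_1r_2$. The second assertion is clear if $d\le r_1$. If $d>r_1$, then \eqref{ineq} with $k=r_1$ gives $a=r_1$. Since $d^2\le2r_1r_2<(r_1+r_2)^2$, we get $d-a<r_2\le r_3$.
\end{proof}

\subsection{About the multiplicity of $A$}

\begin{proposition}\label{ci}
The ring $A$ has a homogeneous system of parameters of colength at most four. In particular it is a complete intersection.
\end{proposition}

\begin{proof}
Let $\Gamma=A/(x,y)$, and let $Z$ be the zero locus of $x$ and $y$ in the orbifold $S$. For $P\in Z$ let $r_P$ be the order of $P$ and $m_P$ the length of $Z$ in an orbifold chart at $P$. By Lemmas \ref{lattice} and \ref{degrees},
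$$\sum_{P\in Z}\frac{m_P}{r_P}=\frac{dd'}{N}\le\frac2{r_3}\, .$$
Since $r_P\le r_3$, the total length $m=\sum m_P$ is $1$ or $2$, and if $m=2$ then every $r_P$ equals $r_3$. In either case the points of $Z$ have a common order $r$, and
$$\frac{dd'}{N}=\frac mr,\qquad d-a<r_3\le\frac{2r}{m}\, .$$

The ring $\Gamma$ is Gorenstein of dimension one with $\omega_\Gamma\simeq\Gamma(b)$, where $b=d+d'-a$. By local duality there are exact sequences
$$0\to\Gamma_k\to H^0(Z,\CO_Z(k))\to(\Gamma_{b-k})^\ast\to0\, .$$
By the choice of $x$ and $y$ we have $\Gamma_j=0$ for $j<d'$, $j\ne0$. Hence the first map is onto whenever $k>d-a$ and $k\ne b$. If $m=2$, one of $k=r,2r$ satisfies these conditions. If $m=1$, one of $k=2r,3r$ does.

For this $k$ the bundle $\CO_Z(k)$ is trivial, since $r\mid k$. Lift a nowhere vanishing section to $z\in A_k$. Then $x,y,z$ is a system of parameters. As $A$ is Cohen--Macaulay,
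$$\dim_\CC A/(x,y,z)=\frac{dd'k}{N}=\frac{mk}{r}\le4\, .$$
A Gorenstein local algebra of length at most four has embedding dimension at most two. So $A$ is Gorenstein of embedding codimension at most two, and by Serre's theorem it is a complete intersection.
\end{proof}

\section{Quotient singularities and Calabi--Yau threefolds}
The link of a log terminal threefold germ $X$ has finite fundamental group \cite{Bra21}. By a \emph{cover} of $X$ we mean the normal germ, finite over $X$, which is determined by a connected covering space of the link. It is again a log terminal threefold germ.

\begin{corollary}
For a log terminal threefold germ $X$ the following are equivalent:
\begin{enumerate}
\item $X$ is a quotient of a smooth germ by a finite group;
\item every cover of $X$ is rigid;
\item the universal cover of $X$ is rigid.
\end{enumerate}
\end{corollary}

\begin{proof}
Covers of an isolated quotient singularity are smooth or isolated quotient singularities, so (1) implies (2) by \cite{Sch71}. Clearly (2) implies (3). If (3) holds, then the universal cover is smooth by Theorem \ref{main}, and $X$ is its quotient by the fundamental group of the link.
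\end{proof}

Rigidity of $X$ alone is not enough, as the germs $X(p,q,\alpha)$ show. One of them occurs on a general anticanonical hypersurface.

\begin{example}
Let $V$ be a general hypersurface of degree $12$ in $\PP(1,1,1,4,5)$, with coordinates $z_1,z_2,z_3,y,t$. It has trivial canonical sheaf. It misses the ambient singular point of order four, and by Bertini's theorem it is smooth away from $(0:0:0:0:1)$. In the orbifold chart $t=1$ its equation is
$$Q(z_1,z_2,z_3)+y^3+(\text{terms of order}\ge4)=0\, ,$$
where $Q$ is a non-degenerate quadratic form and $\mu_5$ acts with weights $1,1,1,-1$. By the equivariant splitting lemma the singularity is $X(2,3,1)$. By Theorem \ref{structure} it persists in every small deformation of $V$. So no small deformation of this Calabi--Yau threefold has only quotient singularities.
\end{example}

\end{document}
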